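\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{definition}{Definition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\kk}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\Ga}{\Gamma}
\newcommand{\Ca}{\mathcal{C}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Nr}{\mathsf{N}_r}
\newcommand{\T}{\mathsf{T}}
\newcommand{\ZZ}{\mathsf{Z}}
\newcommand{\qd}{\mathsf{d}}
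\newcommand{\eps}{\varepsilon}
\newcommand{\slt}{\mathfrak{sl}(2)}

\title[Unified non-semisimple invariants]{Unified Non-Semisimple Invariants
and the Frobenius of the Alexander Variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The nilpotent representations of quantum $\slt$ at roots of unity give
invariants of closed oriented $3$-manifolds with positive first Betti number.
We extend the theorems of Ohtsuki and Habiro on homology spheres to these
invariants, for every manifold with nonzero Alexander polynomial $\Delta$.
Away from finitely many primes, the invariants of all orders come from one
element of a cyclotomic completion, by evaluating it and then applying a
Cartier operator. The Taylor series of this element defines a topological
invariant with coefficients in algebraic de Rham cohomology. The unit root
parts of the invariants of $p$-power order are interpolated by an Iwasawa
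power series, after a twist by the Frobenius attached to the hypersurface
$\Delta=0$. For a surgery on a two-bridge link, the invariants are governed by
the $L$-function of the elliptic curve $X_0(24)$.
\end{abstract}
\maketitle

\section*{Introduction}
A quantum invariant of a $3$-manifold is an infinite list of numbers, one for
each root of unity, and its definition does not say how these numbers are
related. For homology spheres the relation is understood. Ohtsuki \cite{Oh1}
extracted a power series from the Witten-Reshetikhin-Turaev invariants of
prime order, Rozansky \cite{Ro3} showed that it converges $p$-adically to
them, and Habiro \cite{Ha2} found one element of the cyclotomic completion of
$\Z[q]$ which gives them all. Rational homology spheres are treated in
\cite{BBuL}. Much less is known when the first Betti number $b$ is positive.
Ohtsuki \cite{Oh2} defined perturbative invariants for $b=1$, and the LMO
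invariant vanishes for $b>3$ (see \cite{CM}).

When $b>0$ it is natural to use the nilpotent representations of quantum
$\slt$. Geer and Patureau-Mirand \cite{GP} showed that their $6j$-symbols are
Laurent polynomials, and obtained state sums with values in the group ring of
$H_1(M,\Z)$. Costantino, Geer and Patureau-Mirand \cite{CGP} built surgery
invariants $\Nr(M,\omega)$ from the same modules. We prove analogues of the
theorems of Ohtsuki, Rozansky and Habiro for $\Nr$, for all $b\geq1$ and all
$M$ with nonzero Alexander polynomial $\Delta$ (Theorems \ref{T:main} and
\ref{T:inv}).

The statements change in an essential way. The Ohtsuki series now has its
coefficients in de Rham cohomology, and the quantum invariants are recovered
through the Frobenius attached to the hypersurface $\Delta=0$. Here is an
example. Let $M$ be the $0$-surgery on the two-bridge link of Subsection
\ref{SS:example}. Its normalized invariant at a root of unity $\zeta$ is a
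number $\cN_\zeta\in\Z[\zeta]$. Let $a_n$ be the Fourier coefficients of the
modular form $\eta(2z)\eta(4z)\eta(6z)\eta(12z)$. Then for every $n$ prime to
$6$ some polynomial with integer coefficients takes the value
$a_{n/r}\,\cN_\zeta$ at each root of unity $\zeta$ of order $r\mid n$. In
particular $\cN_\zeta\equiv a_p$ modulo $\zeta-1$ if $\zeta$ has prime order
$p\geq5$. If $p$ is ordinary with unit root $u_p$, the numbers
$u_p^{-s}\cN_\zeta$, for $\zeta$ of order $p^s$, are the values of an element
of $\Z_p[[q-1]]$. This is the interpolation pattern of the $p$-adic
$L$-function of an elliptic curve \cite{MTT}.

The closest earlier results concern knots and links. Rozansky \cite{Ro1,Ro2}
found the expansion at $q=1$ with powers of the Alexander polynomial as
denominators. Willetts \cite{Wi} and Martel and Willetts \cite{MW} showed that
a trace on Verma modules becomes, at a root of unity, the
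Akutsu-Deguchi-Ohtsuki polynomial divided by an Alexander polynomial.
Garoufalidis and Wheeler \cite{GW1} lifted the colored Jones polynomial of a
knot to a Habiro ring with Frobenius gluing, in the sense of \cite{GSWZ}. Our
Lemma \ref{L:rational} is a version of these results for links. We also use
the Laplace transform method of \cite{BBlL}. The idea of pushing such series
forward to cohomology classes appears in \cite{GW2}. To our knowledge the
results on closed manifolds below are new. They say nothing when $\Delta=0$,
they omit the orders divisible by finitely many explicit primes, and they
concern $\Nr$ rather than the semisimple invariants.

The first section states the two main theorems, and no representation theory
is needed to read it. The second derives congruences and $p$-adic invariants
from them and treats elliptic curves. All the computations with the quantum
group, including the proofs of the two theorems, are in the third section.

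\section{The unified series}\label{S:series}
Let $M$ be a closed connected oriented $3$-manifold with first Betti number
$b\geq1$. Let $t$ be the order of the torsion subgroup of $H_1(M,\Z)$ and
$\Ga$ the quotient by this subgroup. We write $y^u$ for the monomial of
$u\in\Ga$ and $\Q(\Ga)$ for the fraction field of $\Z[\Ga]$. A basis of $\Ga$
gives variables $y_1,\dots,y_b$ and derivations
$\theta_i=y_i\,\partial/\partial y_i$.

\emph{We assume that the Alexander polynomial $\Delta\in\Z[\Ga]$ of $M$ is not
zero.} We normalize it by $\Delta(y^{-1})=\pm\Delta(y)$ and fix its sign
arbitrarily. The Milnor torsion of $M$ is represented by (see \cite{Tu})
$$
\T=\Delta\quad\text{if }b\geq2,\qquad
\T=\Delta/(y_1-2+y_1^{-1})\quad\text{if }b=1.
$$
A positive integer is \emph{admissible} if it is prime to $2t$ and to the
greatest common divisor of the coefficients of $\Delta$. A root of unity is
admissible if its order is. We write $\zeta_r=e^{2\pi i/r}$.

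The invariant $\Nr(M,\omega)$ of \cite{CGP} is defined for the classes
$\omega\in H^1(M,\C/2\Z)$ that take some value outside $\Z/2\Z$. We use those
which vanish on the torsion of $H_1(M,\Z)$. Such a class gives a nontrivial
character $\chi_\omega(y^u)=e^{-2\pi i\omega(u)}$ of $\Ga$.

\begin{proposition}\label{P:norm}
Let $r\geq3$ be admissible. There is a rational function
$\cN_{\zeta_r}\in\Q(\zeta_r)(\Ga)$, regular at all nontrivial characters, such
that
$$
\Nr(M,\omega)=r^{2b+1}\Big(\frac tr\Big)\,\chi_\omega(\cN_{\zeta_r}),
$$
where $(\frac tr)$ is the Jacobi symbol. If $b\geq2$ then
$\cN_{\zeta_r}\in\Z[\zeta_r][\Ga]$.
\end{proposition}

We define $\cN_\zeta$ for the other roots of order $r$ by Galois conjugation,
and we set $\cN_1=1$.

Let $\psi_r$ be the endomorphism $y^u\mapsto y^{ru}$ of $\Q(\Ga)$. The
\emph{Cartier operator} $\Ca_r$ is given on Laurent polynomials by
$\Ca_r(\sum c_uy^u)=\sum c_{ru}y^u$. It extends uniquely to a linear operator
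on $\Q(\Ga)$ such that
\begin{equation}\label{eq:cartier}
\Ca_r(\psi_r(f)\,g)=f\,\Ca_r(g).
\end{equation}
We have $\Ca_r\Ca_s=\Ca_{rs}$ and $\Ca_r\theta_i=r\theta_i\Ca_r$. When scalars
are extended, $\Ca_r$ is extended linearly. It does not act on $q$ or on
$\zeta$.

A rational function is \emph{$p$-integral} if it equals $f/g$ with
$f,g\in\Z[\Ga]$ and $g\not\equiv0\bmod p$. The product of the translates of
such a $g$ by the characters of order dividing $r$ is $\psi_r(g')$, with
$g'\not\equiv0\bmod p$. Hence $\Ca_r$ preserves $p$-integrality. Let $\cO_p$
be the $p$-adic completion of the ring of $p$-integral functions. Let $\cR$ be
the ring of functions that are $p$-integral for all admissible primes $p$, and
put
$$
\widehat\cR=\varprojlim\ \cR[q]\big/\big((q^n-1)^k\big)
\qquad(n\text{ admissible},\ k\geq1).
$$
An element $\cJ\in\widehat\cR$ has a value $\cJ(\zeta)\in\cR[\zeta]$ at each
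admissible root, and a Taylor series $\sum_k\cJ_k(q-1)^k\in\cR[[q-1]]$.

\begin{theorem}\label{T:main}
There is an element $\cJ\in\widehat\cR$, constructed from a surgery
presentation of $M$, such that for every admissible root of unity $\zeta$, of
order $r$,
\begin{equation}\label{eq:main}
\Ca_r\big(\cJ(\zeta)\big)=\cN_\zeta/\T .
\end{equation}
Its Taylor coefficients lie in $\Z[\frac1{2t}][\Ga][1/P]$, where $P$ is the
product of $\Delta$ and finitely many binomials $1-y^u$ with $u\neq0$.
\end{theorem}

The ring $\cR$ is $p$-adically separated for all admissible $p$. By
\cite[Section 4]{Ha1}, this implies that the Taylor map
$\widehat\cR\to\cR[[q-1]]$ is injective. As $\cJ_0=1/\T$, the single series
$\sum_k\cJ_k(q-1)^k$ determines $\cN_\zeta$ for all admissible $\zeta$. At a
root of order $p^s$ this is explicit. Representing $\cJ$ by a polynomial
modulo $(q^{p^s}-1)^k$, we see that
$\cJ(\zeta)\equiv\sum_{j<k}\cJ_j(\zeta-1)^j$ modulo $(\zeta-1)^k$. So the
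Taylor series converges to $\cJ(\zeta)$ in $\cO_p[\zeta]$, and
\begin{equation}\label{eq:conv}
\cN_\zeta=\T\,\sum_{k\geq0}\Ca_p^{\,s}(\cJ_k)\,(\zeta-1)^k .
\end{equation}

The element $\cJ$ depends on the presentation. We call a rational function
\emph{exact} if it lies in $\sum_i\theta_i\Q(\Ga)$. Multiplication by
$\frac{dy_1}{y_1}\wedge\dots\wedge\frac{dy_b}{y_b}$ identifies the quotient of
$\Q(\Ga)$ by the exact functions with the top de Rham cohomology group
$H^b_{\mathrm{dR}}(\Q(\Ga))$.

\begin{theorem}\label{T:inv}
The series of cohomology classes
$$
\ZZ(M)=\sum_{k\geq0}[\cJ_k](q-1)^k\in H^b_{\mathrm{dR}}(\Q(\Ga))[[q-1]]
$$
depends only on the oriented manifold $M$ and the sign of $\Delta$. If
$b\leq2$, it is determined by $\T$ and the invariants $\cN_{\zeta_p}$ for $p$
in any cofinite set of admissible primes.
\end{theorem}

\section{$3$-manifold invariants}\label{S:inv}
In this section we assume that $b\geq2$, so that $\T=\Delta$.

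\subsection{Congruences}
The values of Habiro's invariant on the $n$\textsuperscript{th} roots of unity
are the values of a polynomial with integer coefficients. The corresponding
statement for $\Nr$ is the following.

\begin{theorem}\label{T:cong}
For every admissible $n$ there is a unique
$\Theta_n(M)\in\Z[\Ga][q]/(q^n-1)$ whose value at each root of unity $\zeta$
of order $r\mid n$ is
$$
\Ca_{n/r}\big(\Delta^{n/r-1}\,\cN_\zeta\big).
$$
In particular $\cN_{\zeta_p}\equiv\Ca_p(\Delta^{p-1})$ modulo $\zeta_p-1$ for
every admissible prime $p$.
\end{theorem}
\begin{proof}
We first find $\Pi\in\Z[\Ga][q]/(q^n-1)$ with values $\psi_r(\Delta)^{n/r}$.
Write $\Delta(y)=\Delta^+(y,-1)$, where $\Delta^+$ has one more variable and
nonnegative coefficients. Then $\Delta^+$ is the graded dimension of a vector
space $V$. Let $c$ be the cyclic permutation of $V^{\otimes n}$, let $\pi_j$
be the graded dimension of its $\zeta_n^j$-eigenspace, and consider
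$\sum_j\pi_jq^j$. Its value at $\zeta_n^k$ is the graded trace of $c^k$. This
is $\psi_r(\Delta^+)^{n/r}$, where $r$ is the order of $\zeta_n^k$. Since $r$
is odd, we obtain $\Pi$ by setting the extra variable equal to $-1$.

Put $\Theta_n=\Ca_n(\Pi\cJ)\in\cR[q]/(q^n-1)$. By \eqref{eq:cartier} and
\eqref{eq:main} it has the stated values. Fourier inversion shows that these
values determine it, and that its coefficients lie in $\frac1n\Z[\Ga]$. They
are also $p$-integral for all $p\mid n$, so they lie in $\Z[\Ga]$.
\end{proof}

\subsection{The $p$-adic series}
Fix an admissible prime $p$. For $P\in\Z[\Ga]$ with $P\not\equiv0\bmod p$, let
$\cA_P\subset\cO_p$ be the $p$-adic completion of $\Z[\Ga][1/P]$. The
inclusion remains injective modulo $p$, so its cokernel is torsion free. The
next lemma is a standard fact of Dwork theory (compare \cite{Ka,BV}), written
with Hida's ordinary projector.

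\begin{lemma}\label{L:ord}
The operator $\Ca_p$ preserves $\cA_P$, and $e(f)=\lim_j\Ca_p^{\,j!}f$ exists
for all $f\in\cA_P$. The map $e$ is a projector onto a free $\Z_p$-module
$\DD_P$ of finite rank, on which $\Ca_p$ is invertible. Moreover
$e\,\theta_i=0$.
\end{lemma}
\begin{proof}
Work modulo $p^k$ and put $P_k=P^{p^{k-1}}$, so that $P_k^p\equiv\psi_p(P_k)$.
Let $\deg g$ be the largest absolute value of an exponent in the Laurent
polynomial $g$. For integers $n\geq1$ and $d\geq0$, let $\cA(n,d)$ be the
finite set of classes of the fractions $g/P_k^n$ with
$\deg g\leq n\deg P_k+d$. For $n'=\lceil n/p\rceil$ we have
$$
\Ca_p(g/P_k^n)\equiv\Ca_p\big(gP_k^{pn'-n}\big)\big/P_k^{n'} .
$$
So $\Ca_p$ maps $\cA(n,d)$ into $\cA(n',\lfloor d/p\rfloor)$, and every orbit
in $\cA_P/p^k$ ends in the finite set $\cA(1,0)$. Therefore $e$ exists, it is
a projector, and $\lim_j\Ca_p^{\,j!-1}$ inverts $\Ca_p$ on its image. This
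image is complete, torsion free and finite modulo $p$, hence free of finite
rank. The last claim follows from $\Ca_p\theta_i=p\theta_i\Ca_p$.
\end{proof}

Every rational function lies in some $\cA_P[1/p]$, so $e$ is defined on
$H^b_{\mathrm{dR}}(\Q(\Ga))$. The pair $(\DD_\Delta,\Ca_p)$ is the unit root
Frobenius module attached to the hypersurface $\Delta=0$ in the torus.

\begin{theorem}\label{T:padic}
There is a unique series $\cL_p(M)\in\DD_\Delta[[q-1]]$ such that for all
$s\geq0$ and all $\zeta$ of order $p^s$,
$$
\cL_p(M)(\zeta)=\Ca_p^{-s}\,e\big(\cN_\zeta/\Delta\big).
$$
For every admissible $p$ it is the image under $e$ of the same series
$\ZZ(M)$.
\end{theorem}
\begin{proof}
Let $P$ be as in Theorem \ref{T:main}, and put
$\cL_p=\sum_ke(\cJ_k)(q-1)^k\in\DD_P[[q-1]]$. By \eqref{eq:conv} it has the
stated values. By Weierstrass preparation, an element of $\Z_p[[q-1]]$ that
vanishes at infinitely many $p$-power roots of unity is zero. This gives
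uniqueness. Since $\DD_\Delta=\DD_P\cap\cA_\Delta$, the module
$\DD_P/\DD_\Delta$ is free. The image of $\cL_p$ in
$(\DD_P/\DD_\Delta)[[q-1]]$ vanishes at all these roots, so it is zero.
\end{proof}

\subsection{Elliptic curves}
We say that $M$ is \emph{of elliptic type} if $b=2$, if the equation
$y_1y_2\Delta=0$ defines a smooth curve $C$ of bidegree $(2,2)$ in
$\PP^1\times\PP^1$, and if all the $\cN_\zeta$ are constant polynomials. The
last condition has a simple topological source, proved in Subsection
\ref{SS:disc}.

\begin{lemma}\label{L:disc}
Let $M$ be the $0$-surgery on a two-component link with linking number zero.
If each component bounds an embedded disk that meets the other component
transversally in at most four points, then all the $\cN_\zeta$ are constant.
\end{lemma}

For $M$ of elliptic type, let $\cE$ be the Jacobian of $C$ and write
$L(\cE,s)=\sum a_nn^{-s}$. Call an admissible prime $p$ \emph{good} if $C$ is
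smooth modulo $p$.

\begin{theorem}\label{T:ell}
Let $M$ be of elliptic type.
\begin{enumerate}
\item If all the prime factors of $n$ are good, there is
$\vartheta_n\in\Z[q]/(q^n-1)$ with $\vartheta_n(\zeta)=a_{n/r}\,\cN_\zeta$ for
each $\zeta$ of order $r\mid n$.
\item Let $p$ be good with $p\nmid a_p$. There is exactly one
$u\in\Z_p^\times$ for which some series in $\Z_p[[q-1]]$ takes the value
$u^{-s}\cN_\zeta$ at each $\zeta$ of order $p^s$, for all $s\geq0$. It is the
unit root $u_p$ of $X^2-a_pX+p$.
\end{enumerate}
\end{theorem}
\begin{proof}
Let $h_n$ be the constant term of $\Delta^{n-1}$ and let $p$ be good. We
recall Stienstra's argument \cite{St} that $\sum h_nX^n/n$ is a logarithm of
the formal group of $\cE$ over $\Z_p$. Let $\mathcal I$ be the ideal sheaf of
$C$ in $Y=\PP^1\times\PP^1$. As $H^1(\cO_Y)=H^2(\cO_Y)=0$, the formal Picard
group of $C$ has points
$$
H^1\big(C,1+X\cO_C[[X]]\big)\cong H^2\big(Y,1+X\mathcal I[[X]]\big).
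$$
Use the product of the standard coverings of the two factors. A top degree
\v Cech cochain is then a section over the torus, and
$H^2(Y,\mathcal I)\cong\Z_p$ by sending $g\Delta$ to the constant term of $g$.
The cocycle $1-X\Delta$ has logarithm $-\sum h_nX^n/n$, as required.

The coefficients of any such logarithm satisfy the Atkin and Swinnerton-Dyer
congruences \cite[\S33]{Haz}:
$$
h_{p^{s+1}}-a_ph_{p^s}+p\,h_{p^{s-1}}\equiv0\pmod{p^{s+1}}
\qquad(s\geq0,\ h_{1/p}=0).
$$
They say that $(1-a_pX+pX^2)\sum h_{p^s}X^s$ lies in $1+pX\Z[[pX]]$. Inverting
this series, we find integers $c_i$ with
\begin{equation}\label{eq:ah}
a_{p^k}=\sum_{i=0}^kp^i\,c_i\,h_{p^{k-i}}\qquad(k\geq0).
\end{equation}

(1) Fourier inversion gives an element $\vartheta_n$ with the required values
and with coefficients in $\frac1n\Z$. Write $n=p^sn'$ with $p\nmid n'$. To
show that the coefficients are $p$-integral, it suffices to show for each
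$\eta$ of order $d\mid n'$ that $\zeta\mapsto\vartheta_n(\eta\zeta)$ agrees on
the $p^s$-th roots of unity with a polynomial over $\Z[\eta]$. Let $T_k(q)$ be
a polynomial representing the coefficient of $y^0$ in
$\Theta_{dp^k}(\eta q)$. If $\zeta$ has order $p^j$ with $j\leq k$, then
$T_k(\zeta)=h_{p^{k-j}}\cN_{\eta\zeta}$. The polynomial
$(q^{p^s}-1)/(q^{p^{s-i}}-1)$ takes the value $p^i$ at $\zeta$ if $j\leq s-i$,
and the value $0$ if $s-i<j\leq s$. By \eqref{eq:ah} and the multiplicativity
of $a_n$, the required polynomial is
$$
a_{n'/d}\sum_{i=0}^sc_i\,\frac{q^{p^s}-1}{q^{p^{s-i}}-1}\,T_{s-i}(q).
$$

(2) The numbers $a_{p^k}$ are $p$-adic units, and $a_{p^{k-s}}/a_{p^k}$ tends
to $u_p^{-s}$ as $k\to\infty$. Represent $\vartheta_{p^k}/a_{p^k}$ by
polynomials. Any limit point of them in the compact ring $\Z_p[[q-1]]$ has the
required values for $u=u_p$. Suppose that another $u$ works too. Both series
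equal $1$ at $q=1$, so their ratio $g$ lies in $\Z_p[[q-1]]$, and
$g(\zeta)=(u_p/u)^s$. The identity $g(q)=(u_p/u)\,g(q^p)$ holds at all
nontrivial $p$-power roots of unity, hence identically. Setting $q=1$ gives
$u=u_p$.
\end{proof}

\subsection{An example}\label{SS:example}
Let $L_m$ be the plat closure of the $4$-braid
$$
\sigma_2^{2}\sigma_1^{2}\sigma_2^{-2}\;\sigma_1^{2m}\;
\sigma_2^{2}\sigma_1^{2}\sigma_2^{-2}.
$$
It is a two-bridge link with linking number zero. The component formed by the
last two strands has no self-crossing and passes four times over the other
one. So it bounds a disk pierced four times. The components of a two-bridge
link are interchangeable, hence Lemma \ref{L:disc} applies.

Put $w=(y_1^{1/2}-y_1^{-1/2})(y_2^{1/2}-y_2^{-1/2})$. Smoothing a crossing of a
factor $\sigma_1^{2k}$ gives the connected sum of the two plats on either side
of it. By the skein relation and the connected sum formula for the Conway
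potential function $\nabla$ (see \cite{Har}), increasing $k$ by one adds to
$\nabla$ the product of $\pm w$ and the potential functions of these two
plats. Thus $\sigma_2^2\sigma_1^{2k}\sigma_2^{-2}$ gives $\nabla=\pm kw$. The
link $L_0$ is the case $k=2$, so $\nabla(L_m)=\pm w(2\pm mw^2)$. The continued
fraction of $L_m$ gives the determinant $|128m-16|$, so the inner sign is a
minus.

Let $M$ be the $0$-surgery on $L_{-1}$. Its Alexander polynomial is
$\pm\nabla/w$, that is
$$
\Delta=(y_1-2+y_1^{-1})(y_2-2+y_2^{-1})+2 .
$$
The curve $C$ is smooth modulo every $p\geq5$. As a quadratic equation in
$y_2$ it has discriminant $-4y_1(2y_1-1)(y_1-2)$. With $X=-2y_1$ it becomes
$Y^2=X(X+1)(X+4)$. This is $X_0(24)$, whose newform is
$\eta(2z)\eta(4z)\eta(6z)\eta(12z)$. Theorem \ref{T:ell} now gives the claims
of the introduction. The example also shows that the Cartier operator in
\eqref{eq:conv} cannot be replaced by the Frobenius of a number field.

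\begin{corollary}
For this $M$, the primes $p$ such that $\zeta_p-1$ divides $\cN_{\zeta_p}$
form an infinite set of density zero. In particular there is no Galois number
field $k$ with a function $f\colon\mathrm{Gal}(k/\Q)\to k$ such that, for
almost all primes $\mathfrak p\mid p$ of $k$, the residue of $\cN_{\zeta_p}$
modulo $\zeta_p-1$ equals the residue of $f(\mathrm{Frob}_{\mathfrak p})$
modulo $\mathfrak p$.
\end{corollary}
\begin{proof}
For $p\geq5$ these are the supersingular primes of $X_0(24)$. There are
infinitely many of them by \cite{El}. The $j$-invariant $2^4\,13^3/9$ is not
an integer, so the curve has no complex multiplication and they have density
zero by \cite{Se}. If $f$ existed, Chebotarev's theorem would show that the
set is finite or has positive lower density.
\end{proof}

\section{Braid calculus}\label{S:braid}
\subsection{The nilpotent modules}
Let $r\geq3$ be odd, $\xi=e^{i\pi/r}$, $\zeta=\xi^2$, and for $z\in\C$ let
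$\xi^z=e^{i\pi z/r}$ and $\{z\}=\xi^z-\xi^{-z}$. A fractional exponent of
$\zeta$ with denominator prime to $r$ is read in $\Z/r\Z$. For example
$\zeta^{1/2}=-\xi$.

We use the ribbon category of weight modules over the unrolled quantum group,
as in \cite[Section 3]{GP}. For $\lambda\in\C$ let $V(\lambda)$ be the module
with basis $v_0,\dots,v_{r-1}$ and action
$$
Hv_i=(\lambda-2i)v_i,\qquad Fv_i=v_{i+1},\qquad
Ev_i=\frac{\{i\}\{\lambda+1-i\}}{\{1\}^2}\,v_{i-1},
$$
where $v_i=0$ for $i\geq r$. Put $x=\xi^{-2\lambda}$. For $\lambda\notin\Z$
this is the simple module $V_{\lambda+1-r}$ of \cite{GP,CGP}. Its modified
dimension, normalized as in \cite{CGP}, is
\begin{equation}\label{eq:d}
\qd(\lambda)=-r\,\frac{\{\lambda+1\}}{\{r\lambda\}}
=r\,\zeta^{1/2}\,\xi^{(1-r)\lambda}\,\frac{1-x/\zeta}{1-x^r}.
\end{equation}
The pivot $K^{1-r}$ acts on $v_i$ by $\xi^{(1-r)\lambda}\zeta^{-i}$. The
braiding is the flip composed with
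$\xi^{H\otimes H/2}\sum_k\frac{\{1\}^{2k}}{\{k\}!}\xi^{k(k-1)/2}E^k\otimes F^k$.

In a tensor product of $m$ such modules, multiply the vector $v_i$ of each
factor by $\xi^{i\lambda_{<}}$, where $\lambda_<$ is the sum of the highest
weights of the factors on its left. Denote the resulting basis by monomials
$w_1^{i_1}\cdots w_m^{i_m}$, and set $w_j^r=0$. Substituting the action in the
formula for the braiding, one finds that
$V(\lambda)\otimes V(\lambda')\to V(\lambda')\otimes V(\lambda)$ is
$\xi^{\lambda\lambda'/2}$ times the value at $q=\zeta$ of
\begin{equation}\label{eq:R}
\check R(w_1^iw_2^j)=\sum_{k=0}^iq^{(i-k)j}\binom ik_{\!q}\,x'^{\,i-k}
\prod_{l=1}^k(1-xq^{i-l})\;w_1^{j+k}w_2^{i-k}.
\end{equation}
Here $x'=\xi^{-2\lambda'}$, $\binom ik_q=(q)_i/\big((q)_k(q)_{i-k}\big)$ and
$(q)_i=\prod_{l=1}^i(1-q^l)$.

Formula \eqref{eq:R} also defines an operator on the whole polynomial ring,
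with $q,x,x'$ indeterminates. Up to the flip it is triangular in each degree,
with diagonal entries $q^{ij}x'^{\,i}$. So its inverse also has coefficients
in $\Z[q^{\pm1},x^{\pm1},x'^{\pm1}]$.

Let $L=L_1\cup\dots\cup L_\ell$ be a framed oriented link with linking matrix
$B$. Present it, with the blackboard framing, as the closure of a braid with
$m$ strands. Suppose that $m_i$ strands belong to $L_i$ and that the first
strand belongs to $L_1$. From now on $x=(x_1,\dots,x_\ell)$, with $x_i$
attached to $L_i$. Let $\beta_q$ be the product of the operators
$\check R^{\pm1}$ along the braid, and put
$$
G(x,q,z)=\sum_{\mathbf i\in\{0\}\times\N^{m-1}}(z/q)^{|\mathbf i|}
\big\langle w^{\mathbf i}\big|\beta_q\big|w^{\mathbf i}\big\rangle
\ \in\ \Z[q^{\pm1},x^{\pm1}][[z]].
$$
Let $S_\zeta(x,z)$ be the finite sum obtained in the same way at $q=\zeta$ in
the quotient by $(w_1^r,\dots,w_m^r)$. Color $L_i$ by $V(\lambda_i)$, with
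$\lambda_1\notin\Z$, and cut the first strand. The renormalized link invariant
is then
\begin{equation}\label{eq:F'}
F'(L)=\qd(\lambda_1)\;
\xi^{\frac12\lambda\cdot B\lambda+(1-r)(\sum_im_i\lambda_i-\lambda_1)}\;
S_\zeta(x,1).
\end{equation}

At $q=1$ the operator $\check R$ is the linear substitution
\begin{equation}\label{eq:gassner}
w_1\mapsto(1-x)w_1+x'w_2,\qquad w_2\mapsto w_1 .
\end{equation}
This is the Fox Jacobian of an Artin generator, so $\beta_1$ is the
substitution by the Gassner matrix $A(x)$ of the braid. For a matrix $g$,
write $g'$ for $g$ without its first row and column. Put
$$
D(x,z)=\det\big(1-zA(x)'\big).
$$

\subsection{Expansion at a root of unity}
\begin{lemma}\label{L:rational}
Let $\zeta$ be any root of unity, of order $r\geq1$, and expand
$G(x,\zeta e^\eps,z)$ in powers of $\eps$. Each coefficient is an element of
$\C[x^{\pm1},z]$ divided by a power of $D(x^r,z^r)$. The constant coefficient
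is $S_\zeta(x,z)/D(x^r,z^r)$.
\end{lemma}
\begin{proof}
Let $\kk=\C(x)$ and $W_j=w_j^r$. Write $\kk[w]=\kk[W]\otimes V$, where $V$ is
spanned by the monomials with all exponents less than $r$. Let $\cD$ be the
algebra of polynomial differential operators in $W$ with coefficients in
$\operatorname{End}V$. For a matrix $g$ let $[g]$ be the corresponding linear
substitution of the $W_j$. If $g$ is invertible, $[g]$ normalizes $\cD$.

Consider one positive crossing, and let $g$ be the matrix \eqref{eq:gassner}
with $x^r,x'^{\,r}$ in place of $x,x'$. We claim that
$\check R\in[g]\,\cD[[\eps]]$. In \eqref{eq:R} write $i=i_0+ri_1$,
$j=j_0+rj_1$ and $k=k_0+rk_1$, and fix the remainders
$i_0,j_0,k_0\in\{0,\dots,r-1\}$. Write $\sim$ for equality up to a factor in
$1+\eps\,\kk[i_1,j_1,k_1][[\eps]]$. Then
$q^{(i-k)j}\sim\zeta^{(i_0-k_0)j_0}$ and
$$
(q)_i\sim(-r^2\eps)^{i_1}\,i_1!\,(\zeta)_{i_0},\qquad
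\prod_{l=1}^k(1-xq^{i-l})\sim(1-x^r)^{k_1}\prod_{l=1}^{k_0}(1-x\zeta^{i_0-l}).
$$
To see this, divide each factor by its leading term in $\eps$ and take
logarithms. On each residue class of $l$ modulo $r$, the coefficient of
$\eps^n$ is a polynomial in $i$ and $l$, and its sum over $l$ is again a
polynomial. Put $\delta=0$ if $k_0\leq i_0$ and $\delta=1$ otherwise. It
follows that
$$
\binom ik_{\!q}\sim\mathrm{const}\cdot(\eps\,i_1)^\delta\binom{i_1-\delta}{k_1}.
$$
Put also $\delta'=\lfloor(j_0+k_0)/r\rfloor$. Every matrix entry, with respect
to $V$, of the coefficient of $\eps^n$ in $\check R$ is therefore a finite sum
of operators that send $W_1^{i_1}W_2^{j_1}$ to
$$
i_1^{\delta}\sum_{k_1}f(i_1,j_1,k_1)\binom{i_1-\delta}{k_1}
\big((1-x^r)W_1\big)^{k_1}\big(x'^{\,r}W_2\big)^{i_1-\delta-k_1}\,
W_1^{j_1+\delta'},
$$
with $f$ a polynomial. We may assume that
$f=f_0(i_1,j_1)\,k_1(k_1-1)\cdots(k_1-d+1)$. Writing
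$\partial_j=\partial/\partial W_j$, the binomial theorem shows that this
operator is
$$
(1-x^r)^d\;W_1^{d+\delta'}\;[g]\;\partial_1^{\,d+\delta}\;
f_0(W_1\partial_1,W_2\partial_2).
$$
This proves the claim.

At $\eps=0$ only $\delta=0$ occurs and $f$ is constant. So the constant term
of $\check R$ is $[g]U$, where $U$ is $\kk[W]$-linear. Since $\check R$ is
bijective, so is $U$, and $U^{-1}\in\cD$. Hence
$\check R^{-1}\in[g^{-1}]\,\cD[[\eps]]$. The operator
$w^{\mathbf i}\mapsto q^{-|\mathbf i|}w^{\mathbf i}$ lies in $\cD[[\eps]]$ too.
Now let $g=A(x^r)$. Each coefficient of $G$ is thus a finite sum of partial
traces of operators $W^\alpha[g]\,\partial^\gamma\otimes X$ with
$X\in\operatorname{End}V$.

The factor $X$ contributes a polynomial in $z$. The other factor contributes
zero unless $\alpha_1=\gamma_1=0$ and $|\alpha|=|\gamma|$. In that case it
contributes the trace of $z^{r\deg}\,W^\alpha[g']\,\partial^\gamma$ on
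$\kk[W_2,\dots,W_m]$. For $\alpha=\gamma=0$ this trace is
$\det(1-z^rg')^{-1}$, by MacMahon's theorem. The derivative of $[g']$ with
respect to its $(i,j)$ entry is $W_i[g']\partial_j$. So in general the trace
is an iterated derivative of $\det(1-z^rg')^{-1}$ with respect to the entries
of $g'$. This gives the denominators. The numerators lie in $\C[x^{\pm1},z]$
because the coefficients of $G$ are Laurent polynomials. Finally, at $\eps=0$
we have $\gamma=0$, so only $\alpha=0$ contributes. These terms form the
operator induced on $\kk[w]/(W)$, which gives $S_\zeta(x,z)$.
\end{proof}

\subsection{The torsion}
Let $L$ be a surgery presentation of $M$. The meridians give a surjection
$\Z^\ell\to\Ga$, $a\mapsto\bar a$, which identifies $\Ga$ with the dual of
$\ker B\subset\Z^\ell$. We also use a bar for the ring morphism
$x^a\mapsto y^{\bar a}$. By \cite{CGP}, every class $\omega$ as in Section
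\ref{S:series} has a presentation for which $\chi_\omega(\bar x_i)\neq1$ for
all $i$. In particular we may assume that $\bar x_i\neq1$ for all $i$, and we
do so. Put
$$
\mu(x)=(1-x_1)\prod_{i=1}^\ell(1-x_i),\qquad \nu=(m_1+1,\dots,m_\ell+1).
$$
A cycle of length $m_i$ has the parity of $m_i+1$, so
$\nu_i\equiv B_{ii}\bmod2$. For $k\in\ker B$ we get
$\nu\cdot k\equiv k\cdot Bk=0$. Hence $\bar\nu=2\rho$ for some $\rho\in\Ga$.

\begin{lemma}\label{L:torsion}
We have $y^{\rho}\,\bar D(y,1)/\bar\mu=\pm\T$.
\end{lemma}
\begin{proof}
By Fox calculus, the torsion of the link exterior is $\kappa=D(x,1)/(1-x_1)$.
Gluing the $i$\textsuperscript{th} solid torus divides it by $1-\bar x_i$ (see
\cite{Tu}). So the formula holds up to a monomial, and it remains to show that
the left side is symmetric up to sign.

Let $x_{(j)}$ be the variable of the $j$\textsuperscript{th} strand. The maps
\eqref{eq:gassner} preserve the vector $\sum_jx_{(1)}\cdots x_{(j-1)}w_j$ and
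the linear form $w_j\mapsto1-x_{(j)}$. So the adjugate of $1-A$ is $\kappa$
times their tensor product, and its trace is $\kappa\,(1-\prod x_i^{m_i})$.
The same maps preserve a form that is sesquilinear for $x\mapsto x^{-1}$
(compare \cite{BN}). In the basis $w_j/(1-x_{(j)})$ its matrix is upper
triangular, with $1/(1-x_{(j)})$ on the diagonal and $1$ above it. Therefore
$A(x^{-1})$ and $A(x)^{-1}$ have the same eigenvalues. Comparing the traces of
the adjugates gives
$$
\kappa(x^{-1})=\pm\kappa(x)\,\prod_ix_i^{m_i}\big/\det A .
$$
Now $\det A=\pm\prod_ix_i^{\sum_jB_{ij}}$, whose image in $\Z[\Ga]$ is $\pm1$.
So inverting the variables multiplies
$\bar D(y,1)/\bar\mu=\bar\kappa/\prod(1-\bar x_i)$ by
$\pm y^{\bar\nu}=\pm y^{2\rho}$.
\end{proof}

\subsection{The surgery formula}
Let $\sigma_+$ and $\sigma_-$ be the numbers of positive and negative
eigenvalues of $B$. Choose a complement $\Sigma$ of $\ker B$ in $\Z^\ell$. On
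$\Sigma$ the form $B$ has determinant $(-1)^{\sigma_-}t$. Let $B^*$ be the
inverse quadratic form on the dual of $\Sigma$, and for $a\in\Z^\ell$ put
$$
Q(a)=\tfrac14\Big(2\ell+2+3\sigma_+-3\sigma_-
-B^*\big((\nu-2a)|_\Sigma\big)\Big)\in\tfrac1{4t}\Z .
$$
For an admissible root $\zeta$ define a linear map by
$\Lambda_\zeta(x^a)=\zeta^{Q(a)}y^{\bar a-\rho}$.

\begin{proof}[Proof of Proposition \ref{P:norm}]
Let $\zeta=\zeta_r$. We show that the required function is
\begin{equation}\label{eq:N}
\cN_\zeta=\frac{y^\rho}{\bar\mu}\;
\Ca_r\Lambda_\zeta\big(\mu(x/\zeta)\,S_\zeta(x,1)\big).
\end{equation}
Suppose that $\chi_\omega(\bar\mu)\neq0$. Lift $\omega$ to
$\operatorname{Hom}(\Ga,\C)$, and let $\lambda^0\in\C^\ell$ be its values on
the meridians, so that $B\lambda^0=0$. By definition (see \cite{CGP} or
\cite[Section 2]{BCGP}),
$$
\Nr(M,\omega)=\delta_+^{-\sigma_+}\delta_-^{-\sigma_-}
\sum_{k\in\{0,\dots,r-1\}^\ell}F'(L)\prod_i\qd(\lambda_i),
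\qquad\lambda=\lambda^0+2k .
$$
The constants $\delta_\pm$, called $\Delta_\pm$ there, are the factors
produced by blowing down a meridian with framing $\pm1$. They equal
$r\,\zeta^{\mp3/4}\gamma_\pm$, where
$\gamma_\pm=\sum_{j\bmod r}\zeta^{\pm j^2}$.

Write $Y^u=\xi^{-2\omega(u)}$, so that $Y^{ru}=\chi_\omega(y^u)$ and
$x^a=Y^{\bar a}\zeta^{-2a\cdot k}$. By \eqref{eq:d} and \eqref{eq:F'}, the
term of index $k$ is
$$
\big(r\zeta^{1/2}\big)^{\ell+1}\,
\frac{Y^{(r-1)\rho}}{\chi_\omega(\bar\mu)}\;
\zeta^{k\cdot Bk+\nu\cdot k}\;\mu(x/\zeta)\,S_\zeta(x,1).
$$
Each monomial $x^a$ of $\mu(x/\zeta)S_\zeta(x,1)$ thus produces
$Y^{\bar a}\sum_k\zeta^{k\cdot Bk+(\nu-2a)\cdot k}$. Split this sum along
$\ker B\oplus\Sigma$. The sum over $\ker B$ is $r^b$ if $\bar a-\rho\in r\Ga$,
and zero otherwise. On $\Sigma$, complete the square and diagonalize $B$
modulo $r$. The sum over $\Sigma$ is
$$
\Big(\frac tr\Big)\,\gamma_+^{\sigma_+}\gamma_-^{\sigma_-}\,
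\zeta^{-B^*((\nu-2a)|_\Sigma)/4}.
$$
As $\sigma_++\sigma_-=\ell-b$, collecting the factors gives
$\Nr(M,\omega)=r^{2b+1}(\frac tr)\chi_\omega(\cN_\zeta)$ with $\cN_\zeta$ as
in \eqref{eq:N}.

This holds on a dense set of characters, so $\cN_\zeta$ does not depend on the
presentation. For any nontrivial character, some presentation has $\bar\mu$
nonzero at this character. So $\cN_\zeta$ is regular away from one point of
the torus, and it is a Laurent polynomial if $b\geq2$. In that case its
coefficients lie in $\Z[\zeta]$, because those of $\bar\mu\,\cN_\zeta$ do and
$\bar\mu$ is a product of binomials $1-y^u$.
\end{proof}

By Galois conjugation \eqref{eq:N} holds for all admissible $\zeta\neq1$. It
also holds for $\zeta=1$, where $S_1=1$.

\subsection{Construction of the series}
Let $n$ be admissible, and write $4tc=1+nc'$ with $c,c'\in\Z$. In
$\Z[\frac1{2t}][q]/((q^n-1)^k)$ define $q^{1/4t}=q^c\,(q^n)^{-c'/4t}$ by the
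binomial series. At $q=\zeta e^\eps$ it expands to $\zeta^{1/4t}e^{\eps/4t}$.
These expansions embed the ring in $\prod_{\zeta^n=1}\C[\eps]/(\eps^k)$, so
the definitions are compatible as $n$ and $k$ vary. Set
$\Lambda(x^a)=q^{Q(a)}y^{\bar a-\rho}$. Applying $\Lambda$ to each coefficient
of $z$, define
$$
G_M=\Lambda\big(\mu(x/q)\,G(x,q,z)\big).
$$

\begin{proof}[Proof of Theorem \ref{T:main}]
Let $\zeta$ be admissible of order $r$. At $q=\zeta e^\eps$ we have
$\Lambda=\Lambda_\zeta\circ\exp\big(\eps\,Q(x\,\partial/\partial x)\big)$. The
second factor is a differential operator at each order in $\eps$. The first
satisfies $\Lambda_\zeta(f(x^r)g)=\bar f(y^r)\Lambda_\zeta(g)$, because
$\zeta^{Q(a)}$ depends only on $a$ modulo $r$. So by Lemma \ref{L:rational},
each coefficient of $G_M$ in $\eps$ is an element of $\C[\Ga][z]$ divided by a
power of $\bar D(y^r,z^r)$. The constant coefficient is
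\begin{equation}\label{eq:GM}
\Lambda_\zeta\big(\mu(x/\zeta)\,S_\zeta(x,z)\big)\big/\bar D(y^r,z^r).
\end{equation}

Fix $n$ and $k$, and let $\Phi(z)$ be a sufficiently high power of
$\prod_{r\mid n}\bar D(y^r,z^r)$. Modulo $(q^n-1)^k$, the product $\Phi\,G_M$
is a power series in $z$ over $\Z[\frac1{2t}][\Ga][q]/((q^n-1)^k)$. Its
expansions modulo $\eps^k$ at all the $n$\textsuperscript{th} roots of unity
are polynomials in $z$. Hence it is itself a polynomial in $z$. By Lemma
\ref{L:torsion}, $\Phi(1)$ is nonzero modulo every admissible prime, so it is
a unit of $\cR$. Put
$$
\cJ=\pm\,(\Phi\,G_M)|_{z=1}\big/\Phi(1)\ \in\ \cR[q]/((q^n-1)^k),
$$
with the sign of Lemma \ref{L:torsion}. This does not change when $\Phi$ is
replaced by a multiple whose value at $1$ is a unit of $\cR$. So these
elements are compatible and define $\cJ\in\widehat\cR$. By \eqref{eq:GM},
\eqref{eq:cartier} and \eqref{eq:N},
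$$
\Ca_r\big(\cJ(\zeta)\big)
=\pm\,y^{-\rho}\,\bar\mu\,\cN_\zeta\big/\bar D(y,1)=\cN_\zeta/\T .
$$
For $n=1$ the denominator is a power of $\bar D(y,1)$, which divides
$P=\bar\mu\Delta$. This gives the claim on the Taylor coefficients.
\end{proof}

\subsection{Invariance of the cohomology class}
To compare two presentations we put a link in $M$ and let its colors vary. We
say that a family $(\Psi_a)_{a\in\Z^b}$ of power series in $q-1$ is
\emph{negligible} if the following two conditions hold.
\begin{itemize}
\item We have $\Psi_a=y^{-a}\sum_kf_k(a)(q-1)^k$ for some polynomials
$f_k\in\Q(\Ga)[a]$.
\item For almost all primes $p$, all the coefficients of all the $\Psi_a$ are
$p$-integral, and $\Ca_p(\Psi_a(\zeta_p))=0$ in $\cO_p[\zeta_p]$.
\end{itemize}

\begin{lemma}\label{L:negl}
All the coefficients of a negligible family are exact.
\end{lemma}
\begin{proof}
Let $f_k$ be the first nonzero polynomial. Divide $\Ca_p(\Psi_a(\zeta_p))=0$
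by $(\zeta_p-1)^k$ and reduce modulo $\zeta_p-1$. For almost all $p$ and all
$a$ we get $\Ca_p(y^{-a}f_k(a))\equiv0\bmod p$. Division by the commuting
operators $\theta_i-a_i$ gives
$$
f_k=f+\sum_i(\theta_i-a_i)g_i,\qquad f\in\Q(\Ga),\quad g_i\in\Q(\Ga)[a].
$$
Now $y^{-a}(\theta_i-a_i)g_i=\theta_i(y^{-a}g_i)$, and $\Ca_p$ kills this
modulo $p$ for large $p$. So $\Ca_p(y^{-a}f)\equiv0$ for all $a$, which means
that $f\equiv0\bmod p$. As this holds for almost all $p$, we have $f=0$.

Let $\tau_i$ be the substitution $y_i\mapsto qy_i$, so that
$\tau_i=\sum_j\binom{\theta_i}j(q-1)^j$. It preserves $p$-integrality, and
$\Ca_p\tau_i=\Ca_p$ at $q=\zeta_p$. Hence the family
$$
(q-1)^{k-1}\sum_i(\tau_i-1)(y^{-a}g_i)
$$
is negligible. Its coefficients are exact and it has the same leading term as
$\Psi_a$. Subtract it and repeat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:inv}]
Fix a framed oriented link $K=K_1\cup\dots\cup K_b$ in $M$ whose components
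represent the basis of $\Ga$. Given a presentation as above, isotope $K$ in
$M$ so that $L\cup K$ is a closed braid with the blackboard framing. We can do
this without changing the braid of $L$ or the first strand. Let
$l_j\in\Z^\ell$ be the vector of linking numbers of $K_j$ with $L$, so that
$y^{\bar l_j}=y_j$.

For $a\in\Z^b$, color $K_j$ by $V(2a_j)$. These colors have degree
$0\in\C/2\Z$, so $\Nr(M,K,\omega)$ is defined, and it is an invariant of the
triple \cite[Section 2]{BCGP}. By \eqref{eq:F'}, adding $K$ replaces
$S_\zeta(x,1)$ in the surgery formula by
$$
S_{\zeta,a}=\zeta^{\varkappa(a)}\,x^{-\sum_ja_jl_j}\,
S^{L\cup K}_\zeta(x,\zeta^{-2a},1),
$$
where $\varkappa$ is a quadratic polynomial with integer coefficients that
does not depend on $r$. When the variables of $K$ equal $1$, the maps
\eqref{eq:gassner} preserve the span of the strands of $K$. They act on this
span by a monomial matrix, and on the quotient by $A(x)$. Hence
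$$
D^{L\cup K}(x,1,1)=D(x,1)\prod_j(1-x^{l_j}).
$$

Repeat the proof of Theorem \ref{T:main} with $G$ replaced by
$$
q^{\varkappa(a)}\,x^{-\sum_ja_jl_j}\,G^{L\cup K}(x,q^{-2a},q,z).
$$
By Lemma \ref{L:rational} for $L\cup K$, the denominators at a root of order
$r$ are powers of $D^{L\cup K}(x^r,1,z^r)$. We obtain elements
$\cJ^{(a)}\in\widehat\cR$. The function
$\T\prod_j(1-y_j)\cdot\Ca_r(\cJ^{(a)}(\zeta_r))$ represents $\Nr(M,K,\omega)$
in the sense of Proposition \ref{P:norm}, so it does not depend on the
presentation. The Taylor coefficients of $\cJ^{(a)}$ are $y^{-a}$ times
polynomials in $a$. Indeed $a$ enters only through $q^{\varkappa(a)}$, through
$q^{-2a}$, and through a monomial to which differential operators are applied.
So the difference of the families given by two sets of choices is negligible.
By Lemma \ref{L:negl}, the classes of the Taylor coefficients of $\cJ^{(a)}$
do not depend on the choices.

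It remains to remove $K$. In the Grothendieck group, $V(0)-V(-2)$ is the
trivial module minus the one-dimensional module of weight $-2r$. The invariant
$F'$ is additive in the color of a closed component, and coloring $K_j$ by the
latter module contributes the factor $x^{rl_j}$. Therefore
$$
\sum_{a\in\{0,-1\}^b}(-1)^{|a|}S_{\zeta,a}=S_\zeta(x,1)\prod_j(1-x^{rl_j}).
$$
The last product cancels the new factor of the denominator. So
$\sum_a(-1)^{|a|}\cJ^{(a)}$ and $\cJ$ agree at $\zeta_p$ for all admissible
$p$. The first nonzero Taylor coefficient of their difference would vanish
modulo all these $p$. Hence their Taylor series are equal, and $\ZZ(M)$ does
not depend on the choices.

Now let $b\leq2$. Consider two manifolds with the same $\T$ and the same
$\cN_{\zeta_p}$ for almost all $p$. The induction of Lemma \ref{L:negl},
without the parameter $a$, applies to the difference of their series once we
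know the following: \emph{if $f\in\Q(\Ga)$ and $\Ca_pf\equiv0\bmod p$ for
almost all $p$, then $f$ is exact.}

Let $\Omega$ be the differential form of $f$. Modulo $p$, the operator $\Ca_p$
is the usual Cartier operator on such forms. Suppose that $b=2$. Taking
partial fractions in $y_2$ and subtracting an exact form, we may assume that
$$
\Omega=\sum_\eta\Omega_\eta\wedge d\log(y_2-\eta),
$$
where the $\eta$ are distinct algebraic functions of $y_1$ and $\Omega_\eta$
is a $1$-form on the curve with function field $\Q(y_1,\eta)$. The Cartier
operator is multiplicative and fixes logarithmic forms. So it kills each
$\Omega_\eta$ modulo almost all primes. Such a $1$-form on a curve over a
number field is exact: this is the additive case of Grothendieck's
$p$-curvature conjecture, a theorem of the Chudnovskys, Andr\'e and Bost (see
\cite[Theorem 2.9]{Bo}). Write $\Omega_\eta=dg_\eta$ with
$g_\eta\in\Q(y_1,\eta)$, choosing conjugate functions for conjugate $\eta$.
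Then $\Omega$ is the differential of the rational form
$\sum_\eta g_\eta\,d\log(y_2-\eta)$. For $b=1$ the same argument shows that
the residues of $\Omega$ vanish modulo almost all primes, so they are zero.
\end{proof}

\subsection{A degree bound}\label{SS:disc}
\begin{proof}[Proof of Lemma \ref{L:disc}]
The component $L_1$ is a round circle around at most four strands of $L_2$,
half of them in each direction. Let $U$ be the tensor product of their colors.
Its weights are even integers $2j$ with $|j|\leq2r-2$. Cut $L_1$. The
resulting tangle is the partial trace over $U$ of the double braiding of
$V(\lambda_1)\otimes U$, composed with an endomorphism of $U$ that does not
depend on $\lambda_1$. If $v\in U$ has weight $2j$, the component in
$v_0\otimes U$ of the double braiding of $v_0\otimes v$ is
$\xi^{2j\lambda_1}v_0\otimes v$. So $F'(L)/\qd(\lambda_1)$ is a Laurent
polynomial in $x_1$ with exponents of absolute value at most $2r-2$.

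By \eqref{eq:d}, $(x_1^r-2+x_1^{-r})\,\qd(\lambda_1)F'(L)$ is then a Laurent
polynomial in $x_1$ with exponents of absolute value at most $2r-1$. The sum
over $k_1$ in the surgery formula keeps only the exponents $0$ and $\pm r$.
Hence the exponents of $y_1$ in $(y_1-2+y_1^{-1})\,\cN_\zeta$ lie in
$\{-1,0,1\}$. As $\cN_\zeta$ is a Laurent polynomial, it does not depend on
$y_1$. The same holds for $y_2$.
\end{proof}

\end{document}
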